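\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\partial}

\title{Complete families of Oka Calabi--Yau manifolds in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q56, 32Q45, 14J32}
\keywords{Oka manifolds, Calabi--Yau complete intersections, entire curves, measure hyperbolicity}

\begin{document}

\begin{abstract}
We prove that, in every dimension $n\geq3$, a Zariski general Calabi--Yau complete intersection of quadrics with one quartic or one quintic is an Oka manifold. In particular it is a holomorphic image of $\CC^n$, and Kobayashi's conjectures on the vanishing of the intrinsic pseudodistance and pseudovolume hold for it. We also prove that, in every dimension $n\geq 3$, the Calabi--Yau hypersurfaces which are Oka form a set with non-empty interior.
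\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A complex manifold $X$ is \emph{Oka} if every holomorphic map from a neighborhood of a compact convex set $K\subset\CC^k$ to $X$ is a uniform limit on $K$ of entire maps; see \cite{Gro,For}. For Calabi--Yau manifolds, this is a strong form of several classical conjectures. Kobayashi \cite{Kob} predicted that their intrinsic pseudodistance vanishes and that they are not measure hyperbolic (see the survey \cite{Voi}), and Campana \cite{Cam} predicted that they contain dense entire curves. K3 surfaces were recently shown to be Oka \cite{OAI}. For the projective ones, the proof starts from covering families of elliptic curves. Such families are not expected on a general Calabi--Yau complete intersection of higher dimension.

Our first result concerns two infinite series of these complete intersections. Their members are simply connected and have Picard number $1$. The word \emph{general} always refers to a non-empty Zariski open set of equations.

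\begin{thm}\label{thm:series}
Let $n\geq3$. A general complete intersection of
\begin{itemize}
\item one quartic and $n-2$ quadrics in $\PP^{2n-1}$, or
\item one quintic and $n-3$ quadrics in $\PP^{2n-2}$
\end{itemize}
is an Oka manifold.
\end{thm}

The second series starts with the quintic threefold. For hypersurfaces of arbitrary dimension, we obtain the following.

\begin{thm}\label{thm:hyp}
Let $n\geq3$. The space of smooth hypersurfaces of degree $n+2$ in $\PP^{n+1}$ has a non-empty subset, open for the classical topology, all of whose members are Oka.
\end{thm}

The standard properties of Oka manifolds (see \cite{For,ForSurj}) then give the next statement.

\begin{cor}
Let $X$ be as in Theorem~\ref{thm:series} or~\ref{thm:hyp}. There is a surjective holomorphic map $\CC^n\to X$, and there is an entire curve with dense image in $X$. The Kobayashi pseudodistance and the Kobayashi--Eisenman pseudovolume form of $X$ vanish identically.
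\end{cor}

Both theorems come from a criterion that involves only two curves. We put $r=n-1$ and $\one=(1,\dots,1)\in\ZZ^r$.

\begin{thm}\label{thm:crit}
For each $n\geq3$, there is an integer $M$ with the following property. Let $X$ be a projective manifold of dimension $n$ with trivial canonical bundle. Let $E\subset X$ be a smooth elliptic curve, let $R\subset X$ be a smooth rational curve, and let $p\in E\cap R$. Assume that:
\begin{enumerate}[a)]
\item The normal bundle of $E$ is a sum $N=L_1\oplus\dots\oplus L_r$ of line bundles of degree $0$, and $\bigotimes L_i^{\beta_i}$ is non-trivial for all $\beta\in\ZZ^r\setminus\ZZ\one$ with $\sum|\beta_i|\leq M$.
\item The normal bundle of $R$ is $\OO(-1)^{\oplus2}\oplus\OO^{\oplus(n-3)}$. The submanifold $V$ of codimension $2$ swept out by the small deformations of $R$ is not tangent to $E$ at $p$.
\item In $N_p=\bigoplus L_{i,p}$, the line $T_pR$ lies in no coordinate hyperplane, and the hyperplane $T_pV$ contains no coordinate axis.
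\end{enumerate}
Then $X$ and all its sufficiently small deformations are Oka.
\end{thm}

The curve $E$ is rigid. We nevertheless fill an open subset of $X$ with holomorphic images of $\CC^*$, whose two ends spiral into $E$ and whose middle part runs several times along $R$. The ends only require a normal form of finite order along $E$. There are thus no small divisors, and this is why the hypotheses are open for the Zariski topology. The cylinders give an approximation property near $E$. They also show that the neighborhoods of $E$ carry few holomorphic sections, which forces that property to spread to all of $X$.

We do not prove that a general Calabi--Yau hypersurface of dimension $n\geq4$ is Oka: on such a hypersurface, an elliptic curve is not expected to meet a rational curve. Nor do we treat every smooth member of the two series.

Let us describe the closest earlier work. Buzzard and Lu \cite{BL} proved that elliptic and Kummer K3 surfaces are dominable by $\CC^2$. Xie and Zhao \cite{XZ} proved that the smooth hypersurfaces of multidegree $(2,\dots,2)$ in a product of lines are Oka. An, Du, Guo, Wang and Xie \cite{ADGWX2} did the same for threefolds of Schoen and of Gross--Popescu. All these manifolds are fibered by complex tori. The local approximation property that we use was introduced in \cite{OAI}, building on work of Alarc\'on and Forstneri\v c \cite{AF}. It implies the Oka property, by \cite{OAI} for surfaces and by \cite{ADGWX} in general. Our Section~\ref{ss:sprays} adapts to any dimension the arguments of \cite[Section~2]{OAI}.

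Normal forms for neighborhoods of elliptic curves go back to Arnold \cite{Arn}; see \cite{Koi,GS} for convergence results in higher codimension under Diophantine conditions. Attaching rational curves to make a curve move is the comb technique of Koll\'ar, Miyaoka and Mori \cite{KMM}. Finally, Proposition~\ref{prop:few} is a variant of Dingoyan's Hartogs phenomenon \cite{Din} for pseudoconcave open subsets of projective manifolds.

\section{Notation, Preliminaries}

\subsection{Notation and conventions}

We denote by $\Delta_\rho\subset\CC$ the open disc of radius $\rho$ centered at $0$, and we put $\Delta=\Delta_1$ and $\Delta^*=\Delta\setminus\{0\}$. Polydiscs are open and may be reduced to a point. A \emph{Jordan disc} is the closure of a Jordan domain in $\CC$. A holomorphic map is \emph{\'etale} if it is locally biholomorphic.

\subsection{The local approximation property}

\begin{defn}
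Let $D$ be a Jordan disc and $P$ a polydisc. Let $f$ be a holomorphic map to $X$, defined on the product of a neighborhood of $D$ with $P$. We say that $f$ is \emph{extendable} if, for every $\Delta_\rho\supset D$ and every polydisc $P'\Subset P$, it is a uniform limit on $D\times P'$ of holomorphic maps $\Delta_\rho\times P'\to X$.

An open subset of $X$ is \emph{good} if all such maps $f$ with values in it are extendable, for all $D$ and $P$. We denote by $Z(X)$ the union of the good open sets.
\end{defn}

The local approximation property of \cite[Definition~2.1]{OAI} asks for the same approximation, with $\Delta_\rho$ replaced by a Jordan disc obtained by attaching a disc to $D$ along an arc. It therefore holds at each point of $Z(X)$.

\begin{thm}[{\cite[Theorem~1.4]{ADGWX}}]\label{thm:LAP}
A complex manifold that has the local approximation property at every point is Oka. In particular, if $Z(X)=X$, then $X$ is Oka.
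\end{thm}

Let $g$ be a holomorphic map from a neighborhood of $D\times\bar P$ to $X$. A \emph{thickening} of $g$ is a holomorphic map $\hat g(z,q,w)$, defined near $D\times\bar P\times\bar T$ for a small polydisc $T\subset\CC^n$ centered at $0$, such that $\hat g(z,q,0)=g(z,q)$ and each $\hat g(z,q,\cdot)$ is injective. Thickenings exist, because the graph of $g$ has a Stein neighborhood \cite{Siu} and $g^*T_X$ is trivial. We recall the usual gluing lemma; compare \cite[Section~5.9]{For}.

\begin{lem}\label{lem:glue}
Let $A,B\subset\CC$ be bounded open sets such that $A\setminus B$ and $B\setminus A$ have disjoint closures and $B\subset D$. Let $h\colon A\times P\times T\to X$ be holomorphic. If $h$ is sufficiently close to $\hat g$ over $A\cap B$, then there are holomorphic maps $\alpha\colon A\times P\to T$ and $\beta\colon B\times P\to T$, as small as we wish, such that
\[
h(z,q,\alpha(z,q))=\hat g(z,q,\beta(z,q))\quad\text{on }(A\cap B)\times P.
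\]
\end{lem}

\begin{proof}
After shrinking $T$, we have $h=\hat g(z,q,w+e(z,q,w))$ over $A\cap B$, with $e$ and $\dd_we$ small. A cut-off function and the Cauchy transform in $z$ give bounded linear operators $\tau_A$, $\tau_B$ from the bounded holomorphic maps on $(A\cap B)\times P$ to those on $A\times P$ and $B\times P$, such that $\tau_Bu-\tau_Au=u$. We solve $u=e(z,q,\tau_Au)$ by the contraction principle and take $\alpha=\tau_Au$, $\beta=\tau_Bu$.
\end{proof}

\subsection{Sprays and discs}\label{ss:sprays}

Let $U$ be a coordinate polydisc around $x\in X$. By a \emph{spray} at $x$, we mean an extendable map $S(z,y)$, with $z$ near $\bar\Delta$ and $y\in U$, such that $S(0,y)=y$. Its \emph{direction} is $\dd_zS(0,x)$.

\begin{lem}\label{lem:span}
If the directions of the sprays at $x$ span $T_xX$, then $x\in Z(X)$.
\end{lem}

\begin{proof}
Let $S_1,\dots,S_n$ be sprays with independent directions, defined on the same $U$. The map
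\[
(h_1,\dots,h_n)\longmapsto S_n(h_n,\dots S_2(h_2,S_1(h_1,x))\dots)
\]
identifies a small polydisc with a neighborhood $O$ of $x$. We may assume that on this polydisc $|h_i|<1/2$ and all partial compositions stay in a compact subset of $U$. Let us show that $O$ is good.

A map $f$ with values in $O$ can be written $f=f_n$, where $f_0=x$ and $f_i=S_i(h_i,f_{i-1})$ for holomorphic functions $h_i(z,q)$. Fix $\Delta_{\rho_0}\supset D$, and attach to $D$ an arc $\gamma$ that ends outside $\bar\Delta_{\rho_0}$. By Mergelyan's theorem, the retraction $D\cup\gamma\to D$ is a uniform limit of polynomials. Composing $f$ with one of them, we may assume that the $h_i$ are defined for $z$ near $D\cup\gamma$. In this neighborhood, choose Jordan discs $D_0\Supset D_1\Supset\dots\Supset D_n\supset D\cup\gamma$. We prove by induction that, for all $\rho<\rho_0$ and $P'\Subset P$, the map $f_i$ is a uniform limit on $(D_i\cap\Delta_\rho)\times P'$ of holomorphic maps $\Delta_\rho\times P'\to X$.

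Let $g$ be such an approximation of $f_{i-1}$, for slightly larger $\rho$ and $P'$. Let $\hat g$ be a thickening which, over $D_{i-1}\cap\Delta_\rho$, takes values in a compact subset of $U$. Choose a Jordan disc $D'$ with $D_i\Subset D'\Subset D_{i-1}$, and put
\[
A=\Delta_\rho\cap\operatorname{int}D_{i-1},\qquad B=\Delta_\rho\setminus D'.
\]
The union of the disjoint compact sets $D_i\cap\bar\Delta_\rho$ and $(D_{i-1}\setminus\operatorname{int}D')\cap\bar\Delta_\rho$ has connected complement, since the annulus $\operatorname{int}D'\setminus D_i$ is not contained in $\bar\Delta_\rho$. Runge's theorem gives a polynomial $\vartheta$ which is close to $1$ on the first set and to $0$ on the second. We then approximate $S_i$ by a map $S$ whose first variable ranges over a disc that contains the values of $\vartheta h_i$ on $A\times P'$. The map $S(\vartheta h_i,\hat g)$ is defined over $A$, and it is as close as we wish to $\hat g$ over $A\cap B$. Lemma~\ref{lem:glue} yields a holomorphic map on $\Delta_\rho\times P'$, which is close to $S_i(h_i,g)$, and hence to $f_i$, over $D_i\cap\Delta_\rho$.
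\end{proof}

We say that an open set $Z\subset X$ is \emph{disc-convex} if, for every map $f$ holomorphic near $\bar\Delta$, the inclusion $f(\dd\Delta)\subset Z$ implies $f(\Delta)\subset Z$. By the continuity principle, such a set is locally pseudoconvex.

\begin{lem}\label{lem:disc}
The set $Z(X)$ is disc-convex.
\end{lem}

\begin{proof}
Assume that $f(\dd\Delta)\subset Z(X)$. It suffices to show that $f(0)\in Z(X)$. Cut $\dd\Delta$ into at least three closed arcs, each mapped by $f$ into a good set. Let $\hat f$ be a thickening. For small $v\in\CC^n$ and $q$ in a small polydisc $P\subset\CC^n$, put $f_v(z,q)=\hat f(z,q+zv)$. We claim that $f_v$ is extendable. Granting this, and identifying $P$ with a neighborhood of $f(0)$ by $\hat f(0,\cdot)$, the maps $f_v$ are sprays whose directions fill an open set. Lemma~\ref{lem:span} then applies.

Let $K$ be the union of $\bar\Delta$ and of the radial segments that join the endpoints of the arcs to $\dd\Delta_{\rho+1}$. Let $\psi$ be a polynomial close to the retraction $K\to\bar\Delta$, and put $g=f_v(\psi(z),q)$. For small $\epsilon>0$, let $A$ and $B$ be the sets of points of $\Delta_\rho$ whose distance to $K$ is $>\epsilon/2$ and $<\epsilon$, respectively. The set $A$ has one component in each sector. That component meets $B$ in a band whose closure is a Jordan disc. Over the band, a sufficiently thin thickening $\hat g$ takes values in a good set. It is therefore approximable there by maps defined over the whole component, with $(q,w)$ as parameters. Lemma~\ref{lem:glue} gives a holomorphic map on $\Delta_\rho\times P'$ which is close to $f_v$ over $\bar\Delta$.
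\end{proof}

\subsection{On open sets with few sections}

\begin{prop}\label{prop:few}
Let $X$ be a projective manifold of dimension $n$ with trivial canonical bundle, and let $H$ be very ample. Let $Z\subset X$ be disc-convex. If a component $Z_0$ of $Z$ satisfies $h^0(Z_0,H^l)=O(l^n)$, then $Z=X$.
\end{prop}

\begin{proof}
We use the Fubini--Study metrics, with K\"ahler form $\omega$. Assume that $Z_0\neq X$, and let $\varrho$ be the distance to $X\setminus Z_0$. As $Z_0$ is locally pseudoconvex, there are $\epsilon,C>0$ such that $\varphi=\max(-\log\varrho,-\log\epsilon)$ satisfies $i\dd\bar\dd\varphi\geq-C\omega$ on $Z_0$; see \cite{Tak,Ele}. For $x\in Z_0$, put
\[
\psi_x(y)=n\log\frac{|x\wedge y|^2}{|x|^2|y|^2}\leq0
\]
in homogeneous coordinates. Fix $l$ so large that, for all $x$, the bundle $H^l$ with the weight $e^{-4\varphi-\psi_x}$ has curvature at least $\omega$.

Let $\varrho(x)$ be small. Multiply a local frame of $H^l$, of norm $1$ at $x$, by a cut-off function at scale $\varrho(x)/2$, and call the result $e$. The squared weighted norm of $\bar\dd e$ is $O(\varrho(x)^2)$. The complement of a hyperplane section in $Z_0$ is Stein \cite{DG}. We solve $\bar\dd u=\bar\dd e$ on it with H\"ormander's estimate \cite{Dem}. The square-integrable holomorphic section $\sigma=e-u$ extends to $Z_0$ and satisfies
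\[
|\sigma(x)|=1,\qquad\int_{Z_0}|\sigma|^2e^{-4\varphi}=O(\varrho(x)^2).
\]
The sections for which this integral is finite form a finite-dimensional space. An orthonormal basis $(\sigma_j)$ of it thus satisfies $\sum|\sigma_j|^2\to\infty$ at $\dd Z_0$.

Each $\sigma_j$ is algebraic over the ring $\bigoplus_kH^0(X,H^{kl})$. Otherwise the spaces $\sigma_j^iH^0(X,H^{(k-i)l})$, $0\leq i\leq k$, would be in direct sum, and $h^0(Z_0,H^{kl})$ would grow at least like $k^{n+1}$. So $\sigma_j$ is bounded near every point of $X$ where the leading coefficient of its equation is non-zero. It follows that $\dd Z_0$ lies in a divisor. The complement of this divisor is connected, hence contained in $Z_0$. Every point of $X$ is the center of a disc whose boundary avoids the divisor, and so $Z=X$.
\end{proof}

\section{The neighborhoods of the two curves}\label{sec:nbhd}

In Sections~\ref{sec:nbhd}--\ref{sec:proof}, we keep the hypotheses of Theorem~\ref{thm:crit}, with $M$ large in terms of $n$. Write $E=\CC/\Lambda$. The bundle $N$ is the quotient of $\CC\times\CC^r$ by
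\[
(x,z)\longmapsto(x+\lambda,\chi(\lambda)z),\qquad\lambda\in\Lambda,
\]
where $\chi=\operatorname{diag}(\chi_1,\dots,\chi_r)$ is unitary. By adjunction, $\det\chi=1$. We put $c=z_1\cdots z_r$.

\subsection{The normal form along $E$}

\begin{lem}\label{lem:nf}
There are polynomials $\theta_0,\dots,\theta_r$ in one variable, vanishing at $0$ and with $\theta_1+\dots+\theta_r=0$, and an \'etale map $\Phi$ from a neighborhood of $\CC\times\{0\}$ in $\CC\times\CC^r$ to $X$, with the following properties. The map $\Phi$ induces the above uniformizations of $E$ and $N$, and the action of $\Lambda$ given by
\[
G_\lambda(x,z)=\Big(x+\lambda+\bar\lambda\theta_0(c),\ \big(\chi_i(\lambda)e^{\bar\lambda\theta_i(c)}z_i\big)_i\Big)
\]
satisfies $\Phi\circ G_\lambda=\Phi+O(|z|^{M-1})$ locally uniformly in $x$, for each $\lambda$.
\end{lem}

Note that $G_\lambda$ preserves $c$ and $dx\wedge dz$, and that $G_{\lambda+\lambda'}=G_\lambda G_{\lambda'}$.

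\begin{proof}
In the universal cover of a tubular neighborhood of $E$, the Stein submanifold $\CC$ has a holomorphic tubular neighborhood \cite{Siu,DG}. This gives a first map $\Phi$, and germs of deck transformations $g_\lambda$ with $\Phi\circ g_\lambda=\Phi$. Give degree $|\beta|$ to the field $z^\beta\dd_x$ and degree $|\beta|-1$ to $z^\beta\dd_{z_i}$. Suppose that $g_\lambda$ agrees in degrees $<k$ with an action $G_\lambda$ of the required form, where $1\leq k\leq M-2$.

The part of degree $k$ of $g_\lambda G_\lambda^{-1}$ is a $1$-cocycle of $\Lambda$ with entire coefficients. The class of each coefficient lies in the $H^1$ of a flat line bundle on $E$. By a), this group vanishes except for the monomials $c^j\dd_x$ and $c^jz_i\dd_{z_i}$ with $k=rj$. For these, it is spanned by the cocycle $\lambda\mapsto\bar\lambda$. After a change of coordinates, the part of degree $k$ is therefore $\bar\lambda v$, where $v=0$ or
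\[
v=c^j\Big(v_0\dd_x+\sum v_iz_i\dd_{z_i}\Big),\qquad v_0,\dots,v_r\in\CC.
\]

It remains to check that $v_1+\dots+v_r=0$. Let $h\,dx\wedge dz$ be the pull-back of the volume form of $X$; it is invariant under the $g_\lambda$. By a) and induction on the degree, the part of $h$ of degree $<k$ is a polynomial in $c$ with constant coefficients, whose constant term $h_0$ is non-zero. The coefficient $h_j(x)$ of $c^j$ then satisfies
\[
h_j(x+\lambda)-h_j(x)=-\bar\lambda(j+1)h_0(v_1+\dots+v_r).
\]
Since $\bar\lambda$ is not a coboundary, the sum vanishes. We add $v_ic^j$ to $\theta_i$ and continue.
\end{proof}

\subsection{The ends}

Let $\tilde X$ be the blow-up of $X$ along $E$, with exceptional divisor $\PP(N)$. Let $\Sigma$ be a complex manifold, and let $u\colon\Sigma\to N$ be a holomorphic map that avoids the zero section and induces an \'etale map $\Sigma\to\PP(N)$. A \emph{collar} of $u$ is a germ of an $n$-dimensional complex manifold along $\Sigma$, with an \'etale map to $\tilde X$ that extends $\Sigma\to\PP(N)$. One obtains a collar by pulling back a smooth tubular neighborhood of $\PP(N)$, and it is unique up to a unique isomorphism. The map $u$ trivializes the normal bundle of $\Sigma$ in the collar.

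\begin{prop}\label{prop:end}
Let $b_1,\dots,b_r\geq1$ be integers with sum $b$. Let $x(\tau,\mu)\in\CC$ and $s(\tau,\mu)\in\CC^r$ be such that $\tau^bx$ and the $\tau^{-b_i}s_i$ are holomorphic near the origin of $\CC\times\CC^{n-2}$. Assume that
\[
Q(\tau,\mu,\delta)=(x(\tau,\mu),\,\delta s(\tau,\mu))
\]
has Jacobian determinant $j(\mu)\delta^{r-1}/\tau$ with $j(0)\neq0$, and that $M$ is large in terms of $n$ and $b$. Then, on a neighborhood $W$ of $0\in\CC^n$, there are
\begin{itemize}
\item an integrable almost complex structure $J$ of class $C^{2n+2}$, which agrees with the standard structure $J_0$ to first order along $\{\tau\delta=0\}$;
\item a $J$-holomorphic \'etale map $\Psi\colon W\setminus\{\tau\delta=0\}\to X$, whose lift to $\tilde X$ makes $W\setminus\{\tau=0\}$ a collar of $(x,s)$, with $s$ corresponding to $\dd_\delta$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\eta=|\tau\delta|$. At the point $(x,z)=Q(\tau,\mu,\delta)$, we have
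\begin{equation}\label{eq:tube}
|z|=O(\eta),\qquad(1+|x|)\,|c|=O(|\delta|^r).
\end{equation}
Choose a smooth function $\vartheta\geq0$ with compact support in some $\Delta_\rho$ such that $\sum_{\lambda\in\Lambda}\vartheta(x-\lambda)=1$. Suppose that $|x-\lambda|<\rho$ and that $W$ is small. By \eqref{eq:tube}, the numbers $\bar\lambda\theta_i(c)$ are small, uniformly in $\lambda$. So $G_{-\lambda}(x,z)$ has its first coordinate in $\Delta_{\rho+1}$, and its other coordinates are $O(\eta)$. Hence
\[
F_\lambda=\Phi\circ G_{-\lambda}\circ Q
\]
is defined and holomorphic on $\{\tau\neq0,\ |x-\lambda|<\rho\}$.

Let $k=2n+3$. Below, $C$ denotes an exponent that depends only on $n$ and $b$; the implied constants may depend on $M$, but not on $\lambda$. The derivatives of order $\leq k$ of $G_{-\lambda}\circ Q$ and of $\vartheta(x-\lambda)$ are $O(\eta^{-C})$, because $\lambda=O(|\tau|^{-b})$ and the exponentials are bounded. The formula for the Jacobian gives $(dF_\lambda)^{-1}=O(\eta^{-C})$ as well. Embed $X$ smoothly in a Euclidean space. On overlaps,
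\[
F_{\lambda'}-F_\lambda=(\Phi\circ G_{\lambda-\lambda'}-\Phi)\circ G_{-\lambda}\circ Q,
\]
where $\lambda-\lambda'$ lies in a finite set. By Lemma~\ref{lem:nf}, this difference and its derivatives of order $\leq k$ are $O(\eta^{M-C})$.

Let $\Psi$ be the nearest-point projection to $X$ of $\sum\vartheta(x-\lambda)F_\lambda$. Then $\Psi-F_\lambda$ satisfies an estimate of the same form. For large $M$ and small $W$, the map $\Psi$ is thus a local diffeomorphism where $\eta\neq0$. Let $J$ be the pull-back by $\Psi$ of the complex structure of $X$. As the pull-back by $F_\lambda$ is $J_0$, we obtain
\begin{equation}\label{eq:J}
\dd^i(J-J_0)=O(\eta^{M-C})\qquad\text{for }i\leq2n+2.
\end{equation}
For large $M$, the structure $J$ extends by $J_0$ to a structure of class $C^{2n+2}$ on $W$. Its Nijenhuis tensor vanishes by continuity, so $(W,J)$ is a complex manifold \cite{NN}.

Near a point with $\delta=0$ and $\tau\neq0$, the map $F_\lambda$ lifts to an \'etale map to $\tilde X$ which gives a collar of $(x,s)$. Since $\Psi-F_\lambda=O(|\delta|^{M-1})$ there, the lift of $\Psi$ extends continuously, hence holomorphically, and has the same differential along $\delta=0$.
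\end{proof}

\subsection{The flop along $R$}\label{ss:flop}

We denote by $\ell\in N_p$ a generator of $T_pR$ and by $\zeta\in N_p^*$ an equation of $T_pV$. Thus $\zeta(\ell)=0$, and by c) all the coordinates of $\ell$ and $\zeta$ are non-zero.

In a neighborhood of $R$, the exceptional divisor of the blow-up $X'$ of $V$ is a family of quadrics $\PP^1\times\PP^1$ with normal bundle $\OO(-1,-1)$. By \cite{FN}, we can contract the other ruling. This presents $X'$ as the blow-up of a manifold $X^+$ along a submanifold $V^+$, and $X^+\setminus V^+$ is an open subset of $X$. By b), the germ of $E$ at $p$ has smooth strict transforms $E'\subset X'$ and $E^+\subset X^+$. Let $N'$ and $N^+$ be their normal bundles.

The inclusions $N'\subset N$ and $N'\subset N^+$ are elementary modifications at $p$. The sections of $N'$ are the sections of $N$ whose value at $p$ is killed by $\zeta$. The sections of $N^+$ are those of $N'$ with a simple pole allowed in the direction of the contracted ruling, and this direction maps to $\ell$ in $N_p$. Let $x_0\in\CC$ lie above $p$. It follows that there is a $\kappa\in\CC$ such that the sections of $N^+$ are the series
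\begin{equation}\label{eq:flop}
\frac{y\,\ell}{x-x_0}+s^0+O(x-x_0)\qquad\text{with }y\in\CC,\quad\zeta(s^0)+\kappa y=0.
\end{equation}
We have $\det N^+=\det N$. The value at $p$ of the section \eqref{eq:flop} lies in the hyperplane $TV^+$ if and only if $y=0$.

Replacing $x_0$ by its translates gives the quadruples
\[
\big(x_0+\lambda,\ \chi(\lambda)\ell,\ \zeta\chi(\lambda)^{-1},\ \kappa\big),\qquad\lambda\in\Lambda,
\]
which we call the \emph{teeth} of $X$.

\section{The model curves}

\subsection{The equations}

We fix the integers
\[
a_i=i,\qquad b_i=r+1-i,\qquad b=\sum a_i=\sum b_i,\qquad\nu=2b=r(r+1).
\]
Consider $\nu$ arbitrary quadruples $(x_\alpha,\ell_\alpha,\zeta_\alpha,\kappa_\alpha)\in\CC\times\CC^r\times(\CC^r)^*\times\CC$. A \emph{model curve} for these data consists of distinct points $t_\alpha\in\CC^*\setminus\{1\}$, numbers $y_\alpha\in\CC$ and functions
\[
x(t)=\sum_{k=-b}^{b}\xi_kt^k,\qquad s_i(t)=\frac{t^{a_i}p_i(t)}{\prod_\alpha(t-t_\alpha)},\quad\deg p_i\leq\nu-r-1,
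\]
such that, for every $\alpha$,
\begin{equation}\label{eq:model}
x(t_\alpha)=x_\alpha,\qquad\operatorname{Res}_{t_\alpha}s=y_\alpha\ell_\alpha,\qquad\zeta_\alpha(s^0_\alpha)+\kappa_\alpha y_\alpha x'(t_\alpha)=0.
\end{equation}
Here $s^0_\alpha$ is the constant term of the Laurent series of $s$ at $t_\alpha$. The function $s_i$ vanishes to order at least $a_i$ at $0$ and at least $b_i$ at $\infty$.

There are $(r+2)\nu+n$ unknowns and $(r+2)\nu$ equations. We add the $n$ equations
\begin{equation}\label{eq:point}
x(1)=0,\qquad s(1)=\one.
\end{equation}
We call a solution of \eqref{eq:model} and \eqref{eq:point} \emph{regular} if the Jacobian of this square system is non-zero and $y_\alpha x'(t_\alpha)\neq0$ for all $\alpha$. Its \emph{velocity} is $(x'(1),s'(1))\in\CC^n$.

\begin{prop}\label{prop:model}
If $M$ is large in terms of $n$, there are $n$ regular model curves with independent velocities, all of whose data are teeth of $X$.
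\end{prop}

We first solve the equations for special data with $\kappa_\alpha=0$. The equations for $x$ then decouple: they prescribe its values at $\nu+1$ points, and they are non-degenerate. By varying the $x_\alpha$, we can make $x'(1)$ general and all $x'(t_\alpha)$ non-zero.

\subsection{The case $n\geq4$}

For each $\alpha$, let $i=i(\alpha)\in\{1,\dots,r\}$ be congruent to $\alpha$ modulo $r$. Choose indices $j=j(\alpha)$ and $k=k(\alpha)$ so that $i$, $j$, $k$ are distinct. In this case, the special data are those of the form
\begin{equation}\label{eq:special}
(x_\alpha,\ e_i,\ e_j^*-\beta_\alpha e_k^*,\ 0),\qquad\beta_\alpha\in\CC^*.
\end{equation}

\begin{lem}\label{lem:high}
The velocities of the regular model curves with data of the form \eqref{eq:special} span $\CC^n$.
\end{lem}

\begin{proof}
For given $t_\alpha$, the conditions on the residues and on $s(1)$ form an invertible linear system in the $p_i$ and $y_\alpha$. Its solution has $y_\alpha\neq0$ and
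\[
s_l(t)=t^{l}\prod_{\gamma\equiv l}\frac{1-t_\gamma}{t-t_\gamma},\qquad1\leq l\leq r.
\]
The remaining equations are $(s_j/s_k)(t_\alpha)=\beta_\alpha$. We use them to define $\beta_\alpha$ as a function of $(t_\gamma)$, and we must show that this map has non-zero Jacobian at a general point.

Let $1\ll|t_1|\ll\dots\ll|t_\nu|$. Then $s_l(t_\alpha)$, for $l\neq i(\alpha)$, is asymptotic, together with its logarithmic derivatives, to
\[
\pm\,t_\alpha^{\,l}\prod_{\gamma\equiv l,\ \gamma<\alpha}t_\gamma/t_\alpha.
\]
So the matrix $(\dd\log\beta_\alpha/\dd\log t_\gamma)$ tends to a triangular matrix. If $\alpha=qr+i$, the exponent of $t_\alpha$ above is $l-q-1$ for $l<i$ and $l-q$ for $l>i$. These integers are distinct, so the diagonal entries are non-zero.

Finally, the numbers $s_l'(1)=l-\sum_{\gamma\equiv l}(1-t_\gamma)^{-1}$ vary independently.
\end{proof}

\subsection{The case $n=3$}

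Here $r=2$ and $\nu=6$. The special data are the $(x_\alpha,\ell_\alpha,\zeta_\alpha,0)$ such that $\ell_\alpha$ and $\zeta_\alpha$ have non-zero coordinates and $\zeta_\alpha(\ell_\alpha)=0$.

\begin{lem}\label{lem:three}
The velocities of the regular model curves with such data span $\CC^3$.
\end{lem}

\begin{proof}
Put $\phi=s_2/s_1=tp_2/p_1$. The equations for $s$ say that $\phi(1)=1$, $s_1(1)=1$ and
\[
\phi'(t_\alpha)=0,\qquad\phi(t_\alpha)=\ell_{\alpha,2}/\ell_{\alpha,1}.
\]
The rational functions of degree $4$ that fix $0$, $1$ and $\infty$ form a variety of dimension $6$. A general one has six simple critical points, and only finitely many of them have given critical values. Hence the map from $\phi$ to its critical values is generically \'etale, and a general $\phi$ gives a regular model curve.

We have $s_2'(1)-s_1'(1)=\phi'(1)$. This number is non-zero in general. It tends to $0$ when one critical point tends to $1$, while $s_1'(1)$ tends to $\infty$. So the vectors $s'(1)$ span $\CC^2$.
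\end{proof}

\subsection{The choice of the teeth}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
In the affine space of $n\nu$ quadruples, let $\mathcal G$ be the set of points whose $n$ groups of $\nu$ quadruples admit regular model curves with independent velocities. This set is constructible, and it is open by the implicit function theorem. So it is Zariski open. Its complement is defined by polynomials of some degree $M_0$ that depends only on $n$. Moreover, $\mathcal G$ is invariant under two operations, for $u,v\in\CC^*$:
\begin{enumerate}[i)]
\item replacing one triple $(\ell_\alpha,\zeta_\alpha,\kappa_\alpha)$ by $(u\ell_\alpha,v\zeta_\alpha,uv\kappa_\alpha)$;
\item replacing all pairs $(x_\alpha,\kappa_\alpha)$ by $(ux_\alpha,\kappa_\alpha/u)$.
\end{enumerate}

We claim that $\mathcal G$ contains a point of the form
\begin{equation}\label{eq:orbit}
(x_\alpha,\ g_\alpha\ell,\ \zeta g_\alpha^{-1},\ \kappa)_\alpha
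\end{equation}
with $g_\alpha$ diagonal. Suppose that $n\geq4$. Take for $g$ the matrix with entries $1/(\epsilon\ell_i)$, $\epsilon\zeta_j$, $-\epsilon\zeta_k/\beta$ in positions $i$, $j$, $k$, and $1$ elsewhere on the diagonal. As $\epsilon\to0$,
\[
(\epsilon g\ell,\ \epsilon\zeta g^{-1},\ \epsilon^2\kappa)\longrightarrow(e_i,\ e_j^*-\beta e_k^*,\ 0).
\]
The claim follows from Lemma~\ref{lem:high}, the openness of $\mathcal G$ and i). Suppose that $n=3$. Lemma~\ref{lem:three} and i) give a point \eqref{eq:orbit} with $0$ in place of $\kappa$. By openness we may replace this $0$ by $\epsilon\kappa$, and ii) proves the claim. In both cases, i) allows us to assume that $\det g_\alpha=1$.

Therefore one of the polynomials defining the complement of $\mathcal G$ restricts to a non-zero function of the $(x_\alpha,g_\alpha)$ with $\det g_\alpha=1$. It is polynomial in each $x_\alpha$, and it involves only characters $g_\alpha^\beta$ with $\sum|\beta_i|\leq M_0$. If $M\geq2M_0$, then by a) those which are distinct modulo $\ZZ\one$ give distinct characters $\chi^\beta$ of $\Lambda$. The functions $\lambda\mapsto(x_0+\lambda)^k\chi^\beta(\lambda)$ are then linearly independent. Our function is thus non-zero at some point with $(x_\alpha,g_\alpha)=(x_0+\lambda_\alpha,\chi(\lambda_\alpha))$.
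\end{proof}

\section{Proof of the criterion}\label{sec:proof}

\subsection{The families of cylinders}

Fix a regular model curve $(x,s)$ whose data are teeth of $X$. We keep the data fixed and drop \eqref{eq:point}. The nearby model curves then form a manifold of dimension $n$, on which $\xi=(x(1),s(1))$ is a system of coordinates. Since $x'(t_\alpha)\neq0$ and $\zeta_\alpha(\ell_\alpha)=0$, equations \eqref{eq:flop} and \eqref{eq:model} say that near $t_\alpha$ the function $s$ is a holomorphic section of $x^*N^+$.

\begin{lem}\label{lem:jac}
The determinant of $\dd(x(t),s(t))/\dd\xi$ equals $1$ for all $t$.
\end{lem}

\begin{proof}
It is a rational function of $t$ with value $1$ at $t=1$. It has no pole at $0$ or $\infty$, because $\sum a_i=\sum b_i=b$. Near $t_\alpha$, let $A(x)s$ be the vector of coordinates of $s$ in a frame of $N^+$. The map $(x,A(x)s)$ is holomorphic in $(t,\xi)$, and $\det A$ is a unit. So there is no pole at $t_\alpha$ either.
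\end{proof}

Rescaling $t$ and rescaling $s$ define a locally free action on this manifold. Let $(x_\mu,s_\mu)$ be a transversal slice through $(x,s)$, where $\mu$ lies in a small polydisc $B\subset\CC^{n-2}$ centered at $0$. By Lemma~\ref{lem:jac}, the map $(x_\mu(t),\delta s_\mu(t))$ has Jacobian $j(\mu)\delta^{r-1}/t$ with $j\neq0$. Consequently $(t,\mu)\mapsto(x_\mu(t),[s_\mu(t)])$ is an \'etale map to $\PP(N)$ for $t\neq0,\infty,t_\alpha(\mu)$. Near $t=t_\alpha(\mu)$, it is an \'etale map to $\PP(N^+)$.

Let $\XX\to\mathcal T$ be a deformation of $X$ over a smooth base, with fibers $X_v$ and $X_0=X$.

\begin{prop}\label{prop:cyl}
After shrinking $B$, there are $\epsilon>0$ and an \'etale map
\[
F\colon\CC^*\times B\times\epsilon\Delta^*\longrightarrow X
\]
with the following properties.
\begin{enumerate}[i)]
\item For $t\neq t_\alpha(\mu)$, the map $F$ extends across $\delta=0$ to an \'etale map to $\tilde X$. In the chart $\Phi$, it is $(x_\mu(t)+O(\delta),\ \delta s_\mu(t)+O(\delta^2))$.
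\item Let $q$ be a point of the domain of $F$. At each $y\in\XX$ close to $F(q)$, the fiber through $y$ has a spray, and the line spanned by its direction tends to $\CC\,\dd_tF(q)$ as $y\to F(q)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Sigma=\PP^1\times B$. We construct a complex manifold $W$ that contains $\Sigma$ as a hypersurface, out of three kinds of pieces.
\begin{itemize}
\item Away from $t=0,\infty,t_\alpha(\mu)$, we take the collar of $(x_\mu,s_\mu)$.
\item Near $t=t_\alpha(\mu)$, we take the collar of the same map relative to $E^+\subset X^+$. Since $y_\alpha\neq0$, the point $[s(t_\alpha)]$ is not on the strict transform of $V^+$. So the complement of $\Sigma$ in this collar maps to $X^+\setminus V^+\subset X$.
\item Near $t=0$ and $t=\infty$, we take the manifolds of Proposition~\ref{prop:end}, with $\tau=t$ and $\tau=1/t$. We denote their complex hypersurfaces $\{\tau=0\}$ by $\Sigma_0$ and $\Sigma_\infty$.
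\end{itemize}
By uniqueness of collars, these germs glue. After shrinking, we obtain $W$ and an \'etale map
\[
\Psi\colon W\setminus(\Sigma\cup\Sigma_0\cup\Sigma_\infty)\longrightarrow X.
\]

In each piece, $s$ trivializes the normal bundle of $\Sigma$. The normal bundle of $\PP^1\times\{0\}$ in $W$ is thus an extension of $\OO$ by $\OO^{\oplus(n-2)}$, hence it is trivial. By Kodaira's theorem \cite{Kod}, the deformations of this curve give an \'etale map $\PP^1\times B\times\epsilon\Delta\to W$. We choose the parameters so that it is the identity of $\Sigma$ for $\delta=0$, and so that $t=0,\infty$ are the intersection points with $\Sigma_0$ and $\Sigma_\infty$. On each curve $\PP^1\times\{\mu\}$, the normal vector $\dd_\delta$ is a constant multiple of $s_\mu$; we rescale $\delta$ to make them equal. Composing with $\Psi$ gives $F$ and i).

Let us prove ii). By a), we have $H^0(N)=H^1(N)=0$. So $E$ deforms to a curve $E_v\subset X_v$, which still satisfies a). The data of Lemma~\ref{lem:nf} can be chosen continuously in $v$. Indeed, the initial tubular neighborhood can be taken in the family, and the finitely many cohomological equations are then solved in flat line bundles whose cohomology has constant dimension. We apply the construction of Proposition~\ref{prop:end} to $X_v$, with the same map $Q$; the curve $R$ plays no role in it. The resulting maps converge to $\Psi$ in $C^\infty$ on compact subsets of $\{\tau\delta\neq0\}$, and \eqref{eq:J} holds uniformly in $v$.

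Let $\Gamma\subset W\setminus\Sigma$ be the rational curve that corresponds to $q$, and let $W'$ be a small neighborhood of it. Near $\Sigma_0$ and $\Sigma_\infty$, we use the maps just constructed. On the rest of $W'$, we use $\Psi$ followed by a smooth trivialization $X\to X_v$. Patching them by cut-off functions gives local diffeomorphisms
\[
\Psi_v\colon W'\setminus(\Sigma_0\cup\Sigma_\infty)\longrightarrow X_v.
\]
By the uniformity of \eqref{eq:J}, the pulled-back complex structures $J_v$ extend to $W'$ and converge in $C^{2n+2}$ to that of $W$. The hypersurfaces $\Sigma_0$ and $\Sigma_\infty$ are complex for $J_v$.

Since $H^1(\Gamma,T_W|_\Gamma(-1))=0$, the Cauchy--Riemann operator along $\Gamma$ with one point constraint is surjective. The implicit function theorem (see \cite[Chapter~3]{MS}) gives a $J_v$-holomorphic sphere, $C^1$-close to $\Gamma$, through each point close to $q$. It has trivial normal bundle and meets each of $\Sigma_0$ and $\Sigma_\infty$ once, transversally. As above, its deformations give an \'etale map $F_v(t,q')$ from the product of $\CC^*$ with a polydisc to $X_v$. The formula $S(z,F_v(t,q'))=F_v(e^zt,q')$ defines the required spray, which is even entire in $z$.
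\end{proof}

\subsection{From $E$ to $X$}

Let $Z$ be the intersection of $X$ with the interior in $\XX$ of $\bigcup_vZ(X_v)$. The set $Z$ is disc-convex. Indeed, a closed disc in $X$ with boundary in $Z$ can be deformed, using a Stein neighborhood of its graph, to a disc in a nearby fiber with any prescribed nearby center. Lemma~\ref{lem:disc} applies to the deformed disc.

\begin{lem}
The curve $E$ is contained in $Z$.
\end{lem}

\begin{proof}
Let $e\in E$, and take it as the origin of $E$. Propositions~\ref{prop:model} and~\ref{prop:cyl} give $n$ maps $F$. Each of them identifies a neighborhood of $(1,0,0)$ with a neighborhood in $\tilde X$ of $[\one]\in\PP(N_e)$. At the point $\Phi(0,w\one)$, the determinant of the $n$ vectors $\dd_tF$ is $w^r(A+O(w))$, where $A\neq0$ is the determinant of the velocities. By Proposition~\ref{prop:cyl}~ii) and Lemma~\ref{lem:span}, this point lies in $Z$ for small $w\neq0$. Disc-convexity gives $e\in Z$.
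\end{proof}

Let $Z_0$ be the component of $Z$ that contains $E$. Let $H$ be very ample, with its Fubini--Study metric of curvature $\omega$.

\begin{lem}\label{lem:growth}
We have $h^0(Z_0,H^l)=O(l^n)$.
\end{lem}

\begin{proof}
Let $\sigma\neq0$ be a section of $H^l$ on $Z_0$ with vanishing order $k$ along $E$. Let $\sigma_k\in H^0(E,\operatorname{Sym}^kN^*\otimes H^l)$ be its leading term. This last space has dimension $O(l(k+1)^{r-1})$, so it suffices to prove that $k=O(l)$.

Fix one map $F$ as in Proposition~\ref{prop:cyl}, and let $U$ be a small neighborhood of $(t,\mu)=(1,0)$. Let $\|\sigma_k\|$ be the supremum of $|\sigma_k|$ on the unit vectors of $N$. On $\PP(N)$, the function $(k+l)^{-1}\log(|\sigma_k(z)|/|z|^k)$ is plurisubharmonic with respect to a fixed K\"ahler form. Such functions with supremum $0$ form a compact set, and the image of $U$ in $\PP(N)$ is open. Hence
\begin{equation}\label{eq:BW}
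\|\sigma_k\|\leq C_0^{k+l}\sup_U|\sigma_k(x_\mu(t),s_\mu(t))|,
\end{equation}
with $C_0$ independent of $k$, $l$ and $\sigma$.

Since $s_\mu$ vanishes at $0$ and $\infty$, there is a closed annulus $A\subset\CC^*$, with $1$ and the $t_\alpha$ in its interior, such that $|s_\mu|\leq1/(2C_0)$ on $\dd A$. For small $\delta\neq0$, the map $f=F(\cdot,\mu,\delta)$ sends the complement in $A$ of small discs around the $t_\alpha$ close to $E$. By disc-convexity, $f(A)\subset Z_0$. The area $\int_Af^*\omega$ stays bounded as $\delta\to0$: by Stokes' formula, its variation is an integral over the cylinder swept out by $\dd A$, and $F$ extends across $\delta=0$ there. The density of $f^*\omega$ is also bounded near $t=1$. Green's formula on $A$, applied to $\log|\sigma\circ f|$, now gives
\[
|\sigma(f(t))|\leq C_1^{\,l}\max_{\dd A}|\sigma\circ f|\qquad\text{for }(t,\mu)\in U.
\]
We divide by $|\delta|^k$ and let $\delta\to0$. With \eqref{eq:BW}, we obtain
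\[
\|\sigma_k\|\leq C_0^{k+l}C_1^{\,l}(2C_0)^{-k}\|\sigma_k\|,
\]
that is, $2^k\leq(C_0C_1)^l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
By Lemma~\ref{lem:growth} and Proposition~\ref{prop:few}, we have $Z=X$. Since $\XX\to\mathcal T$ is proper, $Z(X_v)=X_v$ for all $v$ near $0$. These fibers are Oka by Theorem~\ref{thm:LAP}. We may take for $\XX$ the Kuranishi family, whose base is smooth by the Bogomolov--Tian--Todorov theorem.
\end{proof}

\section{The complete intersections}

\subsection{The configurations}

Let $X\subset\PP^{2m+d-1}$ be defined by $m$ quadrics and one form of degree $d$, so that $n=m+d-2$. Fix a plane $\Pi=\{u_1=\dots=u_k=0\}$, where $k=2m+d-3$, a smooth cubic $E=\{f_3=0\}\subset\Pi$ and a point $p\in E$. We consider the equations
\[
\sum_iu_il_{ji}+O(u^2)=0\quad(1\leq j\leq m),\qquad f_3g+\sum_iu_ih_i+O(u^2)=0,
\]
where $l_{ji}$, $g$ and $h_i$ are forms on $\Pi$ of degrees $1$, $d-3$ and $d-1$. There are three cases:
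\begin{enumerate}[(A)]
\item $d=4$, and $g$ defines a line $R$ through $p$;
\item $d=5$, and $g$ defines a conic $R$ through $p$;
\item $d\geq6$, $m=0$, and $g$ has a linear factor which defines a line $R$ through $p$.
\end{enumerate}
In each case, these equations are parametrized by an affine space $\mathcal P$. We may assume that the plane curve $f_3g=0$ is nodal and that $R$ is smooth.

Let $C$ be $E$ or $R$, and let $D_C\subset C$ be the intersection of $C$ with the other components of the plane curve. The manifold $X$ is smooth along $C$ when the map
\begin{equation}\label{eq:normal}
(l,h)\colon\OO_C(1)^{\oplus k}\longrightarrow\OO_C(2)^{\oplus m}\oplus\OO_{D_C}
\end{equation}
is surjective. The normal bundle sequence then identifies $N_{C/X}$ with its kernel. At $p$, the kernel of $N_{C/X,p}\to\OO_C(1)^{\oplus k}_p$ is the direction of $\Pi$. The divisor $D_C$ imposes independent conditions on forms of degree $d-1$, so \eqref{eq:normal} can be any map of this shape. We will use maps that are direct sums of smaller \emph{blocks}.

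\subsection{The rational curve}

\begin{lem}\label{lem:R}
If $n\geq3$, a general member of $\mathcal P$ satisfies condition b) of Theorem~\ref{thm:crit}.
\end{lem}

\begin{proof}
Suppose that $N_{R/X}$ has the stated splitting. Since $T_pE$ is the direction of $\Pi$, condition b) means that no non-zero section of $N_{R/X}$ vanishes at $p$ as a section of $\OO_R(1)^{\oplus k}$. These conditions are open, so one example suffices.

A general block $\OO_R(1)^{\oplus2}\to\OO_R(2)$ has trivial kernel, which is a subbundle. In case (A), we take $m-1$ of these and one general block $\OO_R(1)^{\oplus3}\to\OO_R(2)\oplus\OO_{D_R}$. Its kernel is a general modification of $\OO(1)\oplus\OO$ at three points, namely $\OO(-1)^{\oplus2}$. In case (B), we take $m$ blocks with trivial kernel and two blocks $\OO_R(1)\to\OO_{D'}$, where each $D'$ consists of three of the six points. In case (C), we distribute the $d-1$ points of $D_R$ among the $d-3$ copies of $\OO_R(1)$. Two copies receive two points each, $p$ being one of these four points, and the other copies receive one.
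\end{proof}

\subsection{The elliptic curve}

When $N=N_{E/X}$ is semistable, its Jordan--H\"older factors are $r$ line bundles of degree $0$ with trivial product. They define a point of the linear system $|r\cdot0|\simeq\PP^{r-1}$ on $\operatorname{Pic}^0(E)$, which we call the \emph{spectrum} of $N$.

\begin{lem}\label{lem:E}
For a general member of $\mathcal P$, the bundle $N$ is semistable, and the spectrum defines a dominant rational map $\mathcal P\dashrightarrow\PP^{r-1}$.
\end{lem}

\begin{proof}
Suppose first that $m=0$. We divide $D_E$ into triples $D_1,\dots,D_r$ and use the blocks $\OO_E(1)\to\OO_{D_i}$. This gives $N=\bigoplus\OO_E(1)(-D_i)$. In case (A), we have $r=1$ and there is nothing more to prove. In case (B), the class of $D_1$ is general. In case (C), we put the three points of $E\cap R$ in different triples. The other points of $D_E$ form a general divisor in $|\OO_E(d-4)|$, so the spectrum is general.

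Now let $m\geq1$ in case (A) or (B). To the examples with $m-1$ quadrics, we add a block $\OO_E(1)^{\oplus2}\to\OO_E(2)$, whose kernel is $\OO_E$. By induction, a general $N$ is semistable, and the closure of the set of spectra contains the hyperplane of spectra in which $\OO_E$ occurs. This closure is irreducible. It is therefore enough to show that $H^0(N)=0$ in general, that is, that \eqref{eq:normal} can be injective on global sections.

A general intersection of $m$ quadrics in $\PP^{2m+3}$ contains a plane, by \cite[Th\'eor\`eme~2.1]{DM}. Generic smoothness for the incidence variety shows that a general matrix $l$ of size $m\times(2m+1)$ gives a surjection
\[
H^0(\Pi,\OO(1))^{\oplus(2m+1)}\longrightarrow H^0(\Pi,\OO(2))^{\oplus m}.
\]
Its kernel $K$ has dimension $3$. The columns of $l$ are linearly independent over $\CC$, since $2m+1\leq3m$. So no non-zero element of $K$ vanishes along a line. We can thus choose successively three points on a line, and a covector at each, whose evaluations are independent on $K$. By openness and projective equivalence, the same holds for any three distinct points of $\Pi$, with a suitable $l$. This settles case (A). In case (B), we use this block with three of the six points. We add the block $\OO_E(1)\to\OO_{D'}$ given by the other three, which are not collinear.
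\end{proof}

\begin{lem}\label{lem:all}
If $n\geq3$, a general member of $\mathcal P$ satisfies conditions a), b) and c) of Theorem~\ref{thm:crit}.
\end{lem}

\begin{proof}
Condition a) excludes finitely many divisors of spectra, so it follows from Lemma~\ref{lem:E}. Condition b) is Lemma~\ref{lem:R}. For c), let $I$ be the non-empty set of indices $i$ with $\ell_i\neq0$. The bundle $\bigotimes_{i\in I}L_i$ does not depend on the numbering of the factors. It defines a rational map from the affine space $\mathcal P$ to the elliptic curve $\operatorname{Pic}^0(E)$, and this map is constant. By Lemma~\ref{lem:E}, this forces $I=\{1,\dots,r\}$. The same argument applies to $\zeta$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:series}]
In cases (A) and (B), let $\Pi$, $E$ and $p$ vary as well. We obtain an irreducible parameter space, and by Lemma~\ref{lem:all} conditions a), b), c) hold on a dense Zariski open subset of it. At a point of this subset, $H^1(N)=0$. So $E$ deforms to a plane cubic on every nearby complete intersection. The quadrics through that cubic contain its plane, and the last equation cuts out on the plane the cubic together with a line or a conic. Our parameter space therefore dominates the space of all complete intersections of the given type. A general one is smooth and contains a configuration satisfying a), b) and c), so Theorem~\ref{thm:crit} applies.
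\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
For $n=3$, this follows from Theorem~\ref{thm:series}. For $n\geq4$, take a general member $X$ of $\mathcal P$ in case (C), with $d=n+2$. It is smooth away from the plane curve $f_3g=0$ by Bertini's theorem. It is smooth along that curve because the $h_i$ have no common zero at its nodes. By Lemma~\ref{lem:all} and Theorem~\ref{thm:crit}, all hypersurfaces close to $X$ are Oka.
\end{proof}

\end{document}
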